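\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\title[The ubiquity of crystalline local systems]{Periodic Higgs bundles and the ubiquity of crystalline local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sO}{\mathcal O}
\newcommand{\sN}{\mathcal N}
\newcommand{\sE}{\mathcal E}
\newcommand{\sX}{\mathcal X}
\newcommand{\MF}{\mathcal{MF}^{\nabla}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Dol}{\mathrm{Dol}}
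\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety of any dimension in characteristic zero. Simpson proved that every flat bundle on $X$ deforms to a complex variation of Hodge structure. We prove a $p$-adic analogue: for almost all $p$, every flat bundle of a given rank deforms to one which underlies a Fontaine--Faltings module, and hence comes from a crystalline local system. Such flat bundles are even Zariski dense in each component of the de Rham moduli space that contains no reducible connection. For components of dimension zero this is a theorem of Esnault and Groechenig. The main step is to show that the inverse Cartier transform permutes these components and induces expanding maps on their generic systems of Hodge bundles. The periodic points of these maps lift to mixed characteristic.
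\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On a complex projective manifold, every flat bundle can be deformed to one underlying a complex polarizable variation of Hodge structure. This is Simpson's ubiquity theorem (Theorem 3 of \cite{Si1}). Sheng and Zuo \cite{SZ} regard the category $\MF$ of Faltings \cite{Fa} as the $p$-adic counterpart of these variations, with Frobenius playing the part of the Hodge metric. They found that its subobjects are governed by the \emph{periodicity} of Higgs bundles, and proposed periodicity as the general link between semistable Higgs bundles and representations. This link is useful to the extent that periodic Higgs bundles exist in mixed characteristic. The purpose of this paper is to prove that they are as ubiquitous as variations of Hodge structure.

Lan, Sheng and Zuo \cite{LSZ2} identified objects of $\MF$ with periodic Higgs--de Rham flows. Over $\bar\F_p$, a semistable Higgs bundle of small rank with vanishing Chern classes is preperiodic (\cite{LSZ2}, \cite{La1}). Lifting a periodic flow to characteristic zero, however, meets two obstructions: one for the Hodge filtration and, in dimension at least two, one for the bundle. On curves there are existence theorems for canonical liftings (\cite{Mo}, \cite{LSYZ}) and for zero Higgs field (\cite{DM}). On an arbitrary variety, the best result known to us is that of Esnault and Groechenig \cite{EG}: \emph{rigid} flat bundles come from $\MF$ for almost all $p$. We remove the rigidity.

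\begin{notation}\label{not}
Fix an integer $r\geq1$, a finitely generated subring $R\subset\C$ smooth over $\Z$, and a smooth projective scheme $\sX$ over $S=\Spec R$ with geometrically connected fibres. A \emph{$p$-adic fibre} is the pull-back $X$ of $\sX$ along a morphism $\Spec W(\kappa)\to S$, where $\kappa$ is a finite field of characteristic $p$. We put $K=W(\kappa)[1/p]$ and $k=\bar\kappa$. We write $M_\dR(X_{\bar K})$ for the moduli space of flat bundles of rank $r$.
\end{notation}

For a variety over a number field, shrinking $S$ means discarding finitely many primes.

\begin{definition}\label{crys}
A flat bundle on $X_{\bar K}$ is \emph{crystalline} if it is isomorphic to $\mathbf H\otimes_{W(\kappa')\otimes_{\Z_p}\sO_E}\bar K$, where $\kappa'/\kappa$ is finite, $E\subset\bar K$ is a finite extension of $W(\kappa')[1/p]$, and $\mathbf H$ is a $p$-torsion free object of $\MF_{[0,p-2]}(X_{W(\kappa')})$ with an action of $\sO_E$.
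\end{definition}

By Faltings' theorem, such a bundle is associated with a crystalline $E$-local system of the same rank, defined on $X$ over a finite unramified extension of $K$.

\begin{theorem}[Theorem \ref{ubiquity}]\label{A}
After shrinking $S$, the following holds for every $p$-adic fibre $X$. Every connected component of $M_\dR(X_{\bar K})$ contains a crystalline flat bundle.
\end{theorem}

Call an irreducible component of $M_\dR$ \emph{simple} if all of its points are irreducible flat bundles. An irreducible isolated point is one example. Examples of positive dimension in higher rank come from fibrations over orbicurves, with generic local monodromy. Theorem \ref{A} is deduced from a density theorem.

\begin{theorem}[Theorem \ref{density}]\label{B}
After shrinking $S$, for every $p$-adic fibre $X$ the crystalline flat bundles are Zariski dense in every simple component of $M_\dR(X_{\bar K})$.
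\end{theorem}

The moduli space is not assumed to be smooth or reduced, and the lifting $X$ of the special fibre is arbitrary.

The proof runs as follows. A simple component has even dimension $2n$, and the graded Higgs bundles of its general points form a projective family of dimension $n$. We show that the Higgs--de Rham operator permutes these families, by dominant rational maps which multiply degrees of curves by at least a constant times $p$ (Theorem \ref{charp}). The permutation is obtained by comparing degrees of nilpotent cones. This comparison replaces the counting of rigid objects in \cite{EG}. Hrushovski's theorem then supplies periodic points, as in \cite{DM} and \cite{EM}. They are isolated because of the expansion, an idea that also appears in \cite{Xie}. Finally, they lie in an open set where the Hodge filtration varies algebraically. The lifting problem there has as many equations as unknowns, and so neither obstruction occurs.

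We indicate the limits of these results. We do not prove density in components which contain reducible connections, and the excluded primes are not made explicit. The deformation in Theorem \ref{A} is one of flat bundles; we do not determine the Betti component of the resulting \'etale local system. Two related problems are of a different nature. The $p$-adic Simpson correspondence concerns representations of the geometric fundamental group; see \cite{XZ} for recent progress. Fixed points of Frobenius on moduli of isocrystals, studied in \cite{Lef}, carry no Hodge filtration and need not give local systems.

\section{The category $\MF$ and the moduli spaces}

\subsection*{Frobenius pull-back}
We assume throughout that $p>4r$. Let $X$ be a $p$-adic fibre, $\sigma$ the Frobenius of $W(\kappa)$, and $X'=X\otimes_\sigma W(\kappa)$. Let $A$ be a $p$-adically complete $W(\kappa)$-algebra and $(\tilde H,\tilde\nabla)$ a bundle with integrable $p$-connection on $X'_A/A$. Choose local coordinates $t_j$ on $X'$. For a local lifting $f:X\to X'$ of the relative Frobenius, $f^*\tilde H$ has the connection $e\otimes1\mapsto\sum_j\tilde\nabla_je\otimes d(f^*t_j)/p$. Two liftings are compared by the Taylor formula
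\begin{equation}\label{taylor}
e\otimes1\longmapsto\sum_I\tilde\nabla^Ie\otimes\frac1{I!}\Big(\frac{f_2^*t-f_1^*t}{p}\Big)^I .
\end{equation}
This glues to a flat bundle $\Psi(\tilde H)$ on $X_A/A$, functorially in $A$, in the following cases (see Ch.~II of \cite{Fa}, \cite{LSZ1}, \cite{LSZ2}).
\begin{itemize}
\item[(a)] $A$ is $p$-torsion free, $\tilde H=\sum_jp^{-j}Fil^jH$ and $\tilde\nabla=p\nabla$. Here $(H,\nabla)$ is a flat bundle with a Griffiths transverse filtration by subbundles, with jumps in $[0,r-1]$. We then write $\Phi(H)=\Psi(\tilde H)$.
\item[(b)] $p^2A=0$, and $\tilde\nabla^I=0$ for $|I|\geq2r$ in all coordinate systems. The sum is truncated. The gluing identities are the formal identities for Taylor series, and they involve only degrees below $p$.
\item[(c)] $pA=0$, so that $\tilde\nabla=\theta$ is a Higgs field, and $\theta^I=0$ for $|I|\geq p$. Up to the sign of $\theta$, this is the inverse Cartier transform $C^{-1}$ of \cite{OV}.
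\end{itemize}
In case (a), $\tilde\nabla^I$ is divisible by $p^{|I|-r+1}$, so the terms of \eqref{taylor} with $|I|\geq p$ vanish modulo $p^2$. Thus the three cases are compatible with reduction. In particular $\Phi(H)$ reduces to $C^{-1}(Gr\,H)$ modulo $p$.

A $p$-torsion free object of $\MF_{[0,r-1]}(X)$ is a filtered flat bundle $\mathbf H$ on $X$ with an isomorphism $\Phi(\sigma^*\mathbf H)\cong\mathbf H$ of flat bundles. Put $X_i=X\otimes_{\sigma^{-i}}W(\kappa)$, so that $X_i=X_{i+1}'$.

\begin{lemma}[cf. \cite{SZ}, \cite{LSZ2}]\label{flow}
Let $m$ be a multiple of $[\kappa:\F_p]$, and let $E/K$ be finite. Suppose given filtered flat bundles $H_i$ on $X_i\otimes\sO_E$ as in \textup{(a)}, for $i\in\Z/m$, with $\Phi(H_i)\cong H_{i+1}$. Then $H_0\otimes\bar K$ is crystalline.
\end{lemma}
\begin{proof}
Let $\kappa'=\F_{p^m}$, and enlarge $E$ to contain $W(\kappa')$. Then $X_{W(\kappa')}\otimes_{\Z_p}\sO_E$ is the disjoint union of the $X_i\otimes\sO_E$. Take for $\mathbf H$ the direct image of the bundle $(H_i)_i$ on $X_{W(\kappa')}$.
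\end{proof}

\subsection*{The moduli spaces over $\C$}
Let $\lambda:M\to\A^1$ be the moduli space of semistable integrable $\lambda$-connections of rank $r$ on $\sX_\C$ with vanishing rational Chern classes. The subscripts $\Dol$ and $\dR$ denote fibres over $0$ and $1$, and $M^s$ is the stable locus. We use the following results of Simpson (\cite{Si1}; \S\S6, 7, 10 of \cite{Si2}; \S\S4, 9, 10 of \cite{Si3}).

Every semistable object is an iterated extension of slope stable \emph{bundles} with vanishing Chern classes. The group $\G_m$ acts by scaling, and $\lim_{t\to0}t\cdot x$ always exists. The Hitchin map $h$ on $M_\Dol$ is proper, and its zero fibre is the \emph{nilpotent cone}. The morphism $\lambda$ is \'etale locally a product. Harmonic metrics trivialize it topologically, preserving stability and the isomorphism classes of the completed local rings of the fibres.

Let $M^\circ$ be the smooth locus of $M^s_{\rm red}$. By a \emph{component} we mean a reduced irreducible component $Z$ of $M$ meeting $M^s$. The trivialization preserves $M^\circ$. Hence $Z\mapsto Z_\Dol$ and $Z\mapsto Z_\dR$ are bijections onto the sets of irreducible components of the two fibres which meet $M^s$. Moreover $Z\subset M^s$ if and only if $Z_\Dol\subset M^s$, if and only if $Z_\dR$ is simple. In that case we call $Z$ simple.

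\begin{proposition}\label{complex}
Let $\nu:\tilde M\to M^s$ be the normalization of $M^s_{\rm red}$.
\begin{itemize}
\item[(i)] $\tilde M$ is smooth over $\A^1$ and $\nu$ is unramified. Let $x$ be a point of $M^s_\Dol$ or $M^s_\dR$, and $Q_x$ the set of tangent vectors to that fibre at $x$ which extend to second order. The tangent spaces to the fibre of $\tilde M$ at the points of $\nu^{-1}(x)$ are distinct, and they are the irreducible components of $Q_x$.
\item[(ii)] The tangent spaces of $\tilde M_\Dol$ carry symplectic forms of $\G_m$-weight one.
\item[(iii)] If $Z$ is a component with $\dim Z_\Dol=2n$, its nilpotent cone has dimension at most $n$, and the part outside $M^\circ$ has dimension less than $n$.
\end{itemize}
\end{proposition}
This is essentially due to Verbitsky \cite{Ve} and Laumon \cite{Lau}; we give a proof in the appendix. Note that $M^\circ$ is the set of points with exactly one preimage under $\nu$.

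Fix a smooth complete intersection curve $Y\subset\sX_\C$. Restriction to $Y$ defines an injective morphism of moduli spaces. Pulling back a power of the determinant line bundle, we obtain an ample line bundle $\Theta$ on $M$. By Riemann--Roch there is a constant $c_0>0$ such that
\begin{equation}\label{theta}
\deg_T\Theta=-c_0\,\mathrm{ch}_2(\sE)\cdot[Y\times T]
\end{equation}
for any family $\sE$ of semistable objects over a smooth projective curve $T$. All degrees will be taken with respect to $\Theta$.

\begin{lemma}\label{source}
Let $Z$ be a simple component, with $\dim Z_\dR=2n$ and normalization $\tilde Z$.
\begin{itemize}
\item[(i)] There is a unique connected component $F=F_Z$ of $\tilde Z^{\G_m}$ whose attracting set is open. It is smooth projective of dimension $n$. The limit map $\pi$ makes the attracting set a vector bundle of rank $n+1$ over $F$, with its scalar action.
\item[(ii)] There is a nonempty open $F^\circ\subset F$, the nonvanishing locus of a section of a power of $\Theta$, with the following properties. The set $\pi^{-1}(F^\circ)$ lies in $M^\circ$, it meets the nilpotent cone only along the zero section, and it has linear fibre coordinates $z_1,\dots,z_n,\lambda$.
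\item[(iii)] Put $U=\pi^{-1}(F^\circ)_\dR\cong F^\circ\times\A^n$. Some dense affine open $U^*\subset U$ has an \'etale cover carrying a universal flat bundle with a filtration as in \textup{(a)}, whose graded Higgs bundle is classified by $\pi$.
\end{itemize}
\end{lemma}
\begin{proof}
We apply \cite{BB} to the smooth variety $\tilde Z$. As all limits exist, exactly one attracting set is open. The fixed locus lies in the nilpotent cone, so $F$ is projective. For $x\in F$ the weights on $T_x\tilde Z_\Dol$ are nonnegative, and the symplectic form pairs weight $a$ with weight $1-a$. So the weights are $0$ and $1$, each $n$ times. The remaining direction, that of $\lambda$, has weight $1$. This gives (i).

By Proposition \ref{complex} (iii), $F$ is an irreducible component of the nilpotent cone of $\tilde Z_\Dol$, and it meets $M^\circ$. Choose $F^\circ\subset M^\circ$ disjoint from the other irreducible components, and small enough to trivialize the bundle. These other components and the complement of $M^\circ$ are closed and $\G_m$-stable, so they miss $\pi^{-1}(F^\circ)$. This gives (ii).

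The flat bundle at the geometric generic point of $U$ has a Griffiths transverse filtration with semistable graded Higgs sheaf (\cite{La1}; Appendix of \cite{LSZ2}). By the Rees construction this sheaf represents the limit. It is therefore stable and locally free. Stability excludes gaps in the grading, so the jumps can be put in $[0,r-1]$. Spreading out gives (iii).
\end{proof}

For a projective scheme $B$ of dimension at most $n$, finite over $M$, let $\deg_nB$ be the degree of its $n$-dimensional fundamental cycle. We write $(h)$ for the ideal generated by the coordinates of $h$. For any component $Z$ with $\dim Z_\Dol=2n$, put
$$w(Z)=\deg_n\big(Z_\Dol\cap V(h)\big).$$
Lemma \ref{source} shows that $w(Z)>0$ when $Z$ is simple.

\subsection*{Spreading out}
By \cite{La1}, $M$ has a model over $S$, the quotient of a parameter scheme of finite type. Its stable locus represents the moduli functor \'etale locally and commutes with base change. Elsewhere the base change map is a finite universal homeomorphism, which is harmless since we compute multiplicities only at stable points.

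Definition \ref{crys} allows us to enlarge $\kappa$. So ``shrinking $S$'' may include passing to a finite \'etale cover. All the objects above extend to a shrunken $S$, and their stated properties are constructible. We may thus assume, in every geometric fibre, that:
\begin{itemize}
\item semistable objects are iterated extensions of slope stable bundles with numerically trivial Chern classes, and \eqref{theta} holds;
\item the components, and the simple components, are the fibres of those over $\C$, with the same dimensions and the same numbers $w(Z)$;
\item Proposition \ref{complex} (i), (iii) and Lemma \ref{source} hold.
\end{itemize}
A \emph{constant} is a number independent of the fibre. We shrink $S$ finitely many more times below, in particular to make $p$ exceed given constants.

\section{Periodic Higgs bundles in positive characteristic}

In this section all schemes are over $k$. A prime marks objects attached to $X'_k$, and unmarked objects are attached to $X_k$.

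\begin{theorem}\label{charp}
There is a constant $c>0$ such that, after shrinking $S$, the following holds for every $p$-adic fibre. There is a dimension preserving permutation $Z\mapsto Z^\flat$ of the simple components with these properties, where $n=\dim F_Z$.
\begin{itemize}
\item[(i)] $C^{-1}$ induces a morphism $\iota:F'_Z\to\tilde Z^\flat_\dR$, birational onto its image.
\item[(ii)] The image of $\iota$ meets the open set $U^*$ of $Z^\flat_\dR$.
\item[(iii)] The rational map $\varphi=\pi\circ\iota:F'_Z\dashrightarrow F_{Z^\flat}$ is dominant, of degree at least $p^n/c$. If $T\to F'_Z$ is a map from a smooth projective curve whose image meets $\iota^{-1}(U)$, then
$$\deg_T\varphi^*\Theta\geq(p/c)\deg_T\Theta .$$
\end{itemize}
\end{theorem}

The map $\varphi$ is the operator $Gr\circ C^{-1}$ of \cite{SZ}. We first deduce the existence of periodic points. Start with a simple component $Z_0$. Apply the theorem to the pairs $(X_i,X_{i+1})$ and put $Z_{i+1}=Z_i^\flat$. Each step is a permutation, so the sequence $(X_i,Z_i)$ is periodic. Let $\ell$ be a period divisible by $[\kappa:\F_p]$. With the evident notation we obtain maps
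$$\iota_i:F_i\to\tilde Z_{i+1,\dR},\qquad\varphi_i:F_i\dashrightarrow F_{i+1}\qquad(i\in\Z/\ell).$$
Call $x\in F_i(k)$ \emph{periodic} if its successive images all lie in the open sets $\iota_j^{-1}(U^*_{j+1})$ and it returns to itself after $m$ steps, for some multiple $m$ of $\ell$.

\begin{corollary}\label{periodic}
Assume $p>c$. The periodic points are Zariski dense in each $F_i$. Each of them is an isolated fixed point of the corresponding $m$-fold composite.
\end{corollary}
\begin{proof}
Let $\psi$ be the $\ell$-fold composite, a dominant rational self-map of $F_i$. Let $D\subset F_i$ be the dense open set where the first $\ell$ steps stay in the prescribed open sets. Both are defined over a finite field, with Frobenius $\mathrm{Fr}$. By Hrushovski's theorem (\cite{Hr}, \cite{Va}), the points $x\in D(k)$ such that $\psi(x)=\mathrm{Fr}^a(x)$ for some $a$ are Zariski dense. For such a point $\psi^j(x)=\mathrm{Fr}^{aj}(x)\in D$ for all $j$, so $x$ is periodic.

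If a curve $T$ through a periodic point were fixed pointwise by the $m$-fold composite, (iii) would give $\deg T\geq(p/c)^m\deg T$. This is impossible.
\end{proof}

The rest of this section proves Theorem \ref{charp}. We rely on two results.

The first concerns the characteristic polynomial $\chi$ of the $p$-curvature of a $\lambda$-connection. Its coordinates are functions on $M$ of weights $p,2p,\dots,rp$. On $M_\Dol$ they generate the Frobenius power $(h)^{[p]}$. Langer \cite{La2} proved that $(\chi,\lambda)$ is a proper map from $M$ to an affine space.

The second is the theorem of Ogus and Vologodsky \cite{OV}. The functor $C^{-1}$ is an exact $k$-linear equivalence between quasi-coherent Higgs modules on $X_k'$ and flat modules on $X_k$ for which any $p$ components of the Higgs field, respectively of the $p$-curvature, have product zero. Locally it is Frobenius pull-back, and the $p$-curvature is the pull-back of the Higgs field up to sign. By linearity it applies to families over any $k$-scheme. It multiplies slopes by $p$, and it preserves and reflects slope stability and numerical triviality of Chern classes. Hence it is an \emph{isomorphism between the closed subschemes of $M'^{\,s}_\Dol$ and $M^s_\dR$ defined by these nilpotence conditions}, and it matches the ideals $(h)$ and $(\chi)$.

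In particular $C^{-1}$ identifies the reduced stable nilpotent loci $\sN'_\Dol$ and $\sN_\dR$. Let $\tilde\sN'_\Dol$ and $\tilde\sN_\dR$ be their preimages under $\nu$.

\begin{lemma}\label{branch}
$C^{-1}$ lifts to a homeomorphism $\tilde\sN'_\Dol\to\tilde\sN_\dR$. Its differential identifies the tangent spaces of $\tilde M'_\Dol$ and $\tilde M_\dR$ at corresponding points.
\end{lemma}
\begin{proof}
Since $3r<p$, the transform identifies the first order neighbourhoods of $\sN'_\Dol$ and $\sN_\dR$, as well as the second order neighbourhoods of their closed points. So it identifies the restrictions of the two cotangent sheaves to these loci, and the cones $Q_x$. Send a point of $\tilde\sN'_\Dol$ or $\tilde\sN_\dR$ to the tangent space of the normalization at that point. By Proposition \ref{complex} (i) this gives two finite injective morphisms into the relative Grassmannians of the common cotangent sheaf. Their images agree, as both consist of the irreducible components of the cones $Q_x$.
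\end{proof}

\begin{lemma}\label{degree}
Let $N$ be an irreducible closed subvariety of the nilpotent cone of $M'_\Dol$ which meets the stable locus. Let $N^\flat\subset M_\dR$ be the closure of the transform of its stable part. Then $(C^{-1})^*\Theta$ is numerically equivalent to $p\Theta$, and $\deg N^\flat=p^{\dim N}\deg N$.
\end{lemma}
\begin{proof}
Let $\bar\sN$ be the invariant theory quotient of the reduced parameter scheme of semistable nilpotent Higgs bundles. It maps finitely and bijectively to the nilpotent cone, and isomorphically over $\sN'_\Dol$. By exactness, $C^{-1}$ takes the universal family to a semistable family. So it defines a morphism $\bar\sN\to M_\dR$, and the numerical equivalence is meant on $\bar\sN$.

By semistable reduction, any curve in $\bar\sN$ is dominated by a smooth projective curve $T$ carrying a corresponding family $\sE$. Filter $\sE$ by subsheaves so that the quotients have zero Higgs field. This shows that $[C^{-1}\sE]=(F_{X/k}\times1)^*[\sE]$ in $K$-theory. The map $Y\times T\to Y'\times T$ has degree $p$, so \eqref{theta} gives the first claim. The second follows because $N\dashrightarrow N^\flat$ is birational.
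\end{proof}

\begin{lemma}\label{special}
Let $B$ be a scheme with $\G_m$-action, finite and equivariant over $M$. If $B_\Dol\cap V(h)$ has dimension at most $n$, so has $B_\dR\cap V(\chi)$, and
$$\deg_n\big(B_\dR\cap V(\chi)\big)\leq\deg_n\big(B_\Dol\cap V((h)^{[p]})\big).$$
\end{lemma}
\begin{proof}
The scheme $B\cap V(\chi)$ is projective over $\A^1$ and is a product over $\G_m$. The flat limit of its nonzero fibres is a closed subscheme of its fibre over $0$.
\end{proof}

The next statement is the heart of the argument. It is not clear a priori that a given component contains any connection with nilpotent $p$-curvature.

\begin{proposition}\label{mass}
Every simple component meets $\sN_\dR$.
\end{proposition}
\begin{proof}
Fix $n$ and consider all components $Z$, simple or not, with $\dim Z_\dR=2n$. In a regular local ring of dimension $n$, the Frobenius power multiplies the colength of an ideal by $p^n$. So Proposition \ref{complex} (iii) and Lemma \ref{special} give
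\begin{equation}\label{upper}
\deg_n\big(Z_\dR\cap V(\chi)\big)\leq p^nw(Z).
\end{equation}

Now let $N$ be an $n$-dimensional irreducible component of the nilpotent cone of one of the $Z'_\Dol$. Its generic point $\eta$ lies in $M'^{\,\circ}$. By Lemma \ref{branch}, the generic point $\eta^\flat$ of $N^\flat$ lies in $M^\circ$, on a unique component $Z_N$, and $\dim Z_{N,\dR}=2n$. Let $(\Lambda,\mathfrak m)$ be the regular local ring of $Z'_\Dol$ at $\eta$. We claim that
\begin{equation}\label{length}
\operatorname{length}\sO_{Z_{N,\dR},\eta^\flat}/(\chi)\geq\operatorname{length}\Lambda/(h).
\end{equation}
There are constants $a$ and $e$ such that $\mathfrak m^a\subset(h)$ and the $e$-th power of the nilradical of $\sO_{M_\dR,\eta^\flat}$ is zero. For $p>rae$, the transform is defined on $\Spec\Lambda/\mathfrak m^{ae}$ and gives a surjection $\sO_{M_\dR,\eta^\flat}\to\Lambda/\mathfrak m^{ae}$. As $\Lambda$ is regular, the nilradical maps into $\mathfrak m^a$. The ideal $(\chi)$ maps into $(h)$. This proves \eqref{length}.

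Distinct $N$ have distinct transforms $N^\flat$. Summing \eqref{length} over all $N$ and using Lemma \ref{degree}, we obtain
$$\sum_Z\deg_n\big(Z_\dR\cap V(\chi)\big)\geq p^n\sum_Zw(Z).$$
So \eqref{upper} is an equality for every $Z$. If $Z$ is simple then $w(Z)>0$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{charp} \textup{(i)}]
For any component $Z$, let $P_Z$ be the full nilpotent cone in the normalization of $Z'_\Dol$, including the nonstable points. It is connected. Indeed, the Stein factorization of the proper equivariant map $h$ is the spectrum of a nonnegatively graded domain with $k$ in degree zero, and only its vertex lies over $0$.

Let $Z^\flat$ be any simple component. The set $\tilde\sN_\dR\cap\tilde Z^\flat_\dR$ is open and closed in $\tilde\sN_\dR$. It is nonempty by Proposition \ref{mass}, and proper by Langer's theorem. By Lemma \ref{branch} it corresponds to a nonempty open and closed subset $P\subset\tilde\sN'_\Dol$. The set $P$ is proper too, being finite over the same closed subset of $\sN'_\Dol\cong\sN_\dR$.

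Choose $Z$ such that $P$ meets $P_Z$. Then $P\cap P_Z$ is open in $P_Z$ and proper, so it is all of $P_Z$. Thus every nilpotent point of $Z'_\Dol$ is stable. Limits of nonstable points are nonstable, so $Z$ is simple. Moreover $F'_Z\subset P_Z$ is carried into $\tilde Z^\flat_\dR$. The generic point of $F'_Z$ lies in $M'^{\,\circ}$, so this map is birational onto its image. It is a morphism because $F'_Z$ is normal and $\nu$ is finite.

The image of $F'_Z$ determines $Z^\flat$. Hence $Z^\flat\mapsto Z$ is an injective self-map of the finite set of simple components, and its inverse is the required permutation. It preserves dimensions by Lemma \ref{branch}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{charp} \textup{(ii)}]
We may assume $n\geq1$. Over $S$, let $B$ be the reduced closure in $\tilde Z^\flat$ of $\G_m\cdot(\tilde Z^\flat_\dR\setminus U^*)$. The fibres of $B_\Dol$ over $S$ have dimension at most $2n-1$. Their local rings at the $n$-dimensional components of the nilpotent cone therefore have dimension at most $n-1$. The theory of Hilbert--Samuel functions gives a constant $c_1$ with
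$$\deg_n\big(B_\Dol\cap V((h)^t)\big)\leq c_1t^{n-1}\qquad(t\geq1)$$
over $\C$. By generic flatness for the finitely generated algebra $\bigoplus_t(h)^t/(h)^{t+1}$, the same bound holds in every fibre after shrinking $S$.

If $b$ is the number of coordinates of $h$, then $(h)^{bp}\subset(h)^{[p]}$. Suppose that $\iota(F'_Z)$ misses $U^*$. Then it lies in $B_\dR\cap V(\chi)$, and Lemmas \ref{degree} and \ref{special} give
$$p^n\leq\deg\iota(F'_Z)\leq c_1(bp)^{n-1}.$$
This fails for large $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{charp} \textup{(iii)}]
Write $F=F_{Z^\flat}$. On the vector bundle $\pi^{-1}(F^\circ)$ the functions $\chi,\lambda$ are homogeneous of positive weights. By Lemma \ref{source} (ii) they vanish simultaneously only on the zero section. Hence
\begin{equation}\label{finite}
(\pi,\chi):U\to F^\circ\times(\text{affine space})\quad\text{is finite.}
\end{equation}
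Since $\chi$ is defined on all of $\tilde Z^\flat_\dR$, the graph of $\pi|_U$ is closed in $F^\circ\times\tilde Z^\flat_\dR$.

Let $\Gamma\subset F\times\tilde Z^\flat_\dR$ be the closure of this graph, formed over $S$. Shrink $S$ so that $U$ is dense in each fibre of $\Gamma$. We have just seen that $\mathrm{pr}_1^{-1}(F^\circ)=U$ over every closed point of $S$, so this holds over $S$. On the affine scheme $U$ the line bundle $\mathrm{pr}_2^*\Theta^{-1}$ is generated by finitely many sections. They extend to $\Gamma$ after multiplication by a power of the section defining $F^\circ$. Thus there is a constant $c_2$ such that $\mathrm{pr}_1^*\Theta^{c_2}\otimes\mathrm{pr}_2^*\Theta^{-1}$ has no base point in $U$.

The closure $\hat F$ of the graph of $\varphi$ maps to $\Gamma_k$. On $\hat F$ consider the nef classes $\alpha=c_2\varphi^*\Theta$ and $\beta=p\Theta$. By Lemma \ref{degree}, $\alpha-\beta$ is numerically equivalent to an effective divisor, which can be chosen to avoid any given point of $\iota^{-1}(U)$. This gives the inequality for curves. It also gives
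$$\alpha^n-\beta^n=(\alpha-\beta)\sum_{j=0}^{n-1}\alpha^j\beta^{n-1-j}\geq0 .$$
So $\varphi$ is dominant, and $c_2^n\deg\varphi\cdot\deg F\geq p^n$. A sufficiently large constant $c$ now satisfies both claims.
\end{proof}

\section{Periodic Higgs bundles in mixed characteristic}

\begin{theorem}\label{density}
After shrinking $S$, for every $p$-adic fibre $X$ and every simple component $Z$, the crystalline flat bundles are Zariski dense in $Z_{\dR,\bar K}$.
\end{theorem}

We keep the cycle $(X_i,Z_i)_{i\in\Z/\ell}$ with $Z_0=Z$. Let $\mathfrak U_i$ be the $p$-adic completion of $U_i^*$. It is a smooth formal scheme of relative dimension $2n$ over $W(\kappa)$.

Consider the filtered family of Lemma \ref{source} (iii). Its $p$-connection $\tilde H$ has stable reduction, so it defines a morphism to $M^s$. This morphism is $u\mapsto p\cdot u$, as one sees after inverting $p$. In the coordinates of Lemma \ref{source} it reads
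\begin{equation}\label{scale}
(x,z,1)\longmapsto(x,pz,p).
\end{equation}
In particular $\tilde H$, and hence $\Phi(H)$, is independent of all choices, locally on the base. So $\Phi$ defines a morphism from $\mathfrak U_i$ to the completion of $M^s_\dR(X_{i+1})$, which reduces to $\iota_i\circ\pi$.

The scheme $U^*_{i+1}$ is defined by a nilpotent ideal in an open subscheme of the moduli space, and $\mathfrak U_i$ is reduced. Hence, on the open set where $\iota_i\circ\pi$ lands in $U^*_{i+1}$, we obtain a morphism
$$\Phi_i:\mathfrak U_i\dashrightarrow\mathfrak U_{i+1}$$
of \emph{smooth} formal schemes. A point of $\mathfrak U_i(\sO_E)$, with $E/K$ finite, is called \emph{periodic} if its successive images are defined and it returns to itself after a multiple of $\ell$ steps.

\begin{proposition}\label{lift}
Periodic points of $\mathfrak U_0$ are crystalline. The reductions of the periodic points of $\mathfrak U_i$ are Zariski dense in $\iota_{i-1}(F_{i-1})$.
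\end{proposition}
\begin{proof}
After enlarging $E$, the points of a periodic orbit lift to the \'etale covers of Lemma \ref{source} (iii). They give filtered flat bundles $H_i$ on $X_i\otimes\sO_E$. The bundles $\Phi(H_i)$ and $H_{i+1}$ define the same $\sO_E$-point of the stable moduli space. Their isomorphisms form a $\G_m$-torsor over $\sO_E$, which is trivial. Lemma \ref{flow} gives the first claim.

Let $x\in F_{i-1}(k)$ be periodic of period $m$, and put $u=\iota_{i-1}(x)$. Then $u$ is fixed by the reduction of the $m$-fold composite $\Phi^m$. The map $\pi$ sends the fixed points of this reduction to fixed points of $\varphi^m$. It does so injectively, because the reduction factors through $\pi$. By Corollary \ref{periodic}, $u$ is therefore an isolated fixed point.

Choose a finite field $\kappa'$ over which $u$ is rational. The completed local ring at $u$ of the fixed scheme of $\Phi^m$ is
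$$A=W(\kappa')[[t_1,\dots,t_{2n}]]\big/\big((\Phi^m)^*t_j-t_j\big)_{1\leq j\leq2n},$$
and $A/p$ is nonzero and Artinian. So the $2n$ equations together with $p$ form a system of parameters in a regular local ring, hence a regular sequence. Thus $A$ is finite, flat and nonzero over $W(\kappa')$, and it has a point in some $\sO_E$. This is a periodic point lifting $u$. By Corollary \ref{periodic} the points $u$ so obtained are dense.
\end{proof}

The reductions fill only half the dimension. To obtain the other half we need the behaviour of $\Phi$ modulo $p^2$. From now on we extend scalars to $W(k)$. Let $\xi_i$ be the generic point of $\iota_{i-1}(F_{i-1})$. The local ring $\sO_i$ of $\mathfrak U_i$ at $\xi_i$ is regular of dimension $n+1$.

\begin{lemma}\label{linear}
Let $p,g_1,\dots,g_n$ generate the maximal ideal of $\sO_{i+1}$. Then
$$\Phi_i^*g_j\equiv p\,l_j(z)\pmod{p^2},$$
where $l_1,\dots,l_n\in k(F_i)[z_1,\dots,z_n]$ have degree one and linearly independent linear parts.
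\end{lemma}
\begin{proof}
In the locus $\lambda=p$ of $\pi^{-1}(F_i^\circ)$, consider the ideal $J=(p,z_1,\dots,z_n)$. Modulo $J$, the (\'etale local) universal $p$-connection is a nilpotent Higgs bundle of rank $r$. Modulo $J^2$ it therefore satisfies $\tilde\nabla^I=0$ for $|I|\geq2r$. Case (b) of \eqref{taylor} gives a morphism $\Psi:V(J^2)\to M_\dR$. Modulo $p^2$ the map \eqref{scale} factors through $V(J^2)$, and its composite with $\Psi$ is $\Phi_i$.

Lift the $g_j$ to local functions on $M_\dR$. At the generic point of $F_i$ we can write
$$\Psi^*g_j=b_jp+\sum_sa_{js}z_s\in J/J^2,\qquad a_{js},b_j\in k(F_i).$$
Composing with \eqref{scale} gives the formula, with $l_j=b_j+\sum_sa_{js}z_s$.

Modulo $p$ the map $\Psi$ is $C^{-1}$. By Lemma \ref{branch}, at a general point of $F_i$ its differential identifies the tangent spaces of $Z_{i,\Dol}$ and $Z_{i+1,\dR}$. It also identifies those of $F_i$ and its image, because $C^{-1}$ is an immersion. The matrix $(a_{js})$ represents the induced map of normal spaces, so it is invertible.
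\end{proof}

\begin{proof}[Proof of Theorem \ref{density}]
By Proposition \ref{lift} it suffices to show that the periodic points are Zariski dense in $U^*_{0,\bar K}$, and we may assume $n\geq1$.

Consider all pairs $(i,P)$, where $P$ is a function on a formal open neighbourhood of $\xi_i$ in $\mathfrak U_i$ which vanishes at all periodic points of that neighbourhood and has nonzero reduction $\bar P$. Suppose the periodic points are not dense. They form a Galois stable set, so they are annihilated by a nonzero function on $U^*_{0,K}$. Rescaling it, we see that such a pair exists.

Let $\mu(P)$ be the order of vanishing of $\bar P$ at $\xi_i$. Proposition \ref{lift} shows that $\mu(P)\geq1$. Choose a pair $(i+1,P)$ with $\mu(P)$ minimal. We shall construct a pair with smaller order.

Let $d$ be the order of $P$ for the maximal ideal $(p,g_1,\dots,g_n)$ of $\sO_{i+1}$. Then $d\leq\mu(P)$, and
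$$P=\sum_{|I|\leq d}c_I\,p^{d-|I|}g^I$$
with $c_I\in\sO_{i+1}$, at least one of them a unit. The reduction of $\Phi_i^*c_I$ is the residue class $\bar c_I\in k(\xi_{i+1})=k(F_i)$. By Lemma \ref{linear},
$$\Phi_i^*P=p^dP_1,\qquad\bar P_1=\sum_{|I|\leq d}\bar c_I\,l(z)^I .$$
So $\bar P_1$ is a nonzero polynomial in $z$ of degree at most $d$.

The function $P_1$ is defined on the part of $\mathfrak U_i$ lying over a dense open subset of $F_i$. This part contains $\xi_i$ by Theorem \ref{charp} (ii), (iii). Since $\Phi_i$ maps periodic points to periodic points, $P_1$ vanishes at the periodic points of its domain. Thus $(i,P_1)$ is one of our pairs.

The generic fibre of $\pi:U_{i,k}\to F^\circ_{i,k}$ is the affine space $\A^n$ over $k(F_i)$. In it, $\xi_i$ is a closed point of degree $\deg\varphi_{i-1}\geq p^n/c$. The coordinates of $\chi$ are polynomials in $z$ of degree at most $rp$. They vanish at $\xi_i$, and they have finitely many common zeros by \eqref{finite}. So $\bar P_1$ and $n-1$ general linear combinations of them define a finite scheme. Its length at $\xi_i$ is at least $\mu(P_1)$. B\'ezout's theorem gives
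$$\mu(P_1)\cdot p^n/c\ \leq\ d\,(rp)^{n-1}\ \leq\ \mu(P)\,(rp)^{n-1}.$$
For $p>cr^{n-1}$ this yields $\mu(P_1)<\mu(P)$, a contradiction.
\end{proof}

\section{Application: the ubiquity theorem}

\begin{theorem}\label{ubiquity}
After shrinking $S$, for every $p$-adic fibre $X$, each connected component of $M_\dR(X_{\bar K})$ contains a crystalline flat bundle.
\end{theorem}
\begin{proof}
Shrink $S$ so that Theorem \ref{density} holds in all ranks up to $r$. In the given connected component choose a semisimple flat bundle $H_1\oplus\dots\oplus H_s$, with the $H_j$ irreducible and $s$ as large as possible. Let $D_j$ be an irreducible component through $H_j$ of the de Rham moduli space in the corresponding rank. Direct sum maps the connected variety $\prod_jD_j$ into the given connected component. By the maximality of $s$, no $D_j$ contains a reducible point. So each $D_j$ is simple, and contains a crystalline bundle by Theorem \ref{density}. After passing to common fields $\kappa'$ and $E$, the direct sum of these bundles is crystalline.
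\end{proof}

A flat bundle degenerates to its semisimplification. Hence every flat bundle of rank $r$ on $X_{\bar K}$ can be deformed to a crystalline one.

\section{Appendix: the singularities of the moduli space}

We prove Proposition \ref{complex}. The argument for (i) and (ii) follows the ideas of \cite{Ve}. Let $\omega$ be a K\"ahler form on $\sX_\C$ and let $d=\dim\sX_\C$.

\medskip
{\itshape Step 1. Proof of \textup{(i)} and \textup{(ii)}.} Let $H$ be an irreducible harmonic bundle. On forms with values in $\operatorname{End}H$ we have the operators $D''=\bar\partial+\theta$, $D'=\partial+\theta^*$ and $D=D'+D''$. They have the same spaces $\mathcal H^a$ of harmonic forms \cite{Si1}. By \S10 of \cite{Si2}, both $M_\Dol$ and $M_\dR$ are formally isomorphic at $H$ to the quadratic cone
$$Q=\{\eta\in\mathcal H^1:\ \text{the harmonic part of }\eta\wedge\eta\text{ is zero}\}.$$
Its points are exactly the tangent vectors which extend to second order.

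For a form $\eta$ of type $(a,b)$ put $j\eta=-i^{\,b-a}\eta^*$. Then $j$ is an antilinear isometry which preserves the graded bracket and exchanges $D'$ and $D''$ up to unit scalars. So it commutes with harmonic projection. On $1$-forms $j^2=-1$, which makes $\mathcal H^1$ a quaternionic vector space.

We claim that $Q$ is stable under the quaternions. Let $\eta\in Q$ and put $\zeta=j\eta\in Q$. It suffices to show that the harmonic part $\alpha$ of $[\eta,\zeta]$ vanishes. The form $\alpha$ is traceless. Its contraction with $\omega$ is a traceless flat endomorphism, hence zero, so $\alpha$ is primitive. This settles the case $d=1$. For $d\geq2$, cyclicity of the trace gives
$$\tr\big([\eta,\zeta]\wedge[\eta,\zeta]\big)=-2\tr(\eta\wedge\eta\wedge\zeta\wedge\zeta).$$
As $\eta\wedge\eta$ is $D$-exact, we get $\int\tr(\alpha\wedge\alpha)\,\omega^{d-2}=0$. But $j\alpha=-\alpha$, so the Hodge--Riemann relations make this integral a nonzero multiple of $\|\alpha\|^2$. The claim follows.

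Consequently $Q$ is complex analytic for both $i$ and $j$. The second fundamental form of its smooth locus is then bilinear for both, so its value on $(iv,jv')$ is obtained from its value on $(v,v')$ by multiplying by $ij$, and also by $ji$. It is therefore zero. As $Q$ is a cone, its irreducible components are quaternionic linear subspaces. Together with the local product structure of $M\to\A^1$, this proves (i).

The form $\Omega(\eta,\zeta)=\int\tr(\eta\wedge\zeta)\,\omega^{d-1}$ has weight one on $M_\Dol$. We have $\Omega(\eta,j\eta)\neq0$ for $\eta\neq0$, so $\Omega$ is nondegenerate on every quaternionic subspace. This proves (ii).

\medskip
{\itshape Step 2. Proof of \textup{(iii)}.} Let $B\subset M_\Dol$ be a closed algebraic subset whose image in $M_\dR$ is also algebraic. We show that its nilpotent cone has dimension at most $\frac12\dim B$. Taking $B=Z_\Dol$ and $B=Z_\Dol\setminus M^\circ$ then gives (iii).

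By the Lefschetz theorem, restriction to $Y$ is a closed topological embedding of moduli spaces. It is holomorphic for both complex structures. So we may replace $\sX_\C$ by $Y$. The moduli space for $Y$ is covered by finitely many direct sum maps from products of stable moduli spaces. These maps have finite fibres and are holomorphic for both structures. Their sources are hyperk\"ahler manifolds \cite{Hi}, in which the nilpotent cone is isotropic \cite{Lau}.

The preimage of $B$ is analytic for both structures. So are its iterated singular loci, since an analytic set is smooth exactly where it is a $C^1$-submanifold. Each resulting stratum is thus a quaternionic submanifold, hence holomorphic symplectic, of dimension at most $\dim B$. An isotropic subvariety of it has at most half that dimension. \qed

\end{document}
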